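# Characters of stable linear groups over arbitrary rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the extreme characters of the stable general linear group and the stable elementary group of an arbitrary ring: each is given by a module and a character of a relative $K_1$-group. This yields explicit lists for $SL_\infty(\mathbb Z)$ and $GL_\infty(\mathbb Z_p)$, and an asymptotic description of the irreducible characters of $SL_n(\mathbb Z/m)$ that is uniform in $m$.

## 1. Introduction

A character of a group is a positive definite class function $\chi$ with $\chi(1)=1$. Characters form a convex set, whose extreme points classify the finite factor representations [BH]. For a ring $R$, the stable linear group $GL(R)$ is the union of the groups $GL_n(R)$, and $E(R)$ is the subgroup generated by the elementary matrices. A finite $R$-module $M$ provides a character of these groups: $GL_n(R)$ permutes $M^n$, and the proportion of points fixed by $g$ does not depend on $n$.

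We consider the problem of finding all extreme characters of $GL(R)$ and $E(R)$. It was solved for infinite fields by Kirillov [Ki] and for finite fields by Skudlarek [Sk]. The corresponding problem for the infinite symmetric group was solved by Thoma [Th]. For $U(\infty)$ the answer is the Edrei–Voiculescu theorem, and unitary groups of simple AF algebras were treated by Enomoto and Izumi [EI]. In finite rank, Bekka [Be] showed that an extreme character of $SL_n(\mathbb Z)$, $n\ge3$, is supported on the centre or comes from some $SL_n(\mathbb Z/m)$. Lavi and Levit [LL] generalized this to commutative Noetherian rings. These results lead back to finite groups whose irreducible characters are not known for general $n$. To our knowledge the stable problem has remained open for $\mathbb Z$, for $\mathbb Z_p$, and even for $\mathbb Z/4$.

Our main theorem (Theorem 3.5) solves it for every ring. The extreme characters are the functions
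$$g\longmapsto \frac{\omega(g)}{|(g-1)M^n|},\qquad g\in GL_n(R).$$
Here $M$ is an arbitrary module and $1/\infty=0$. The factor $\omega$ is a character of $K_1(R,I)$, where $I$ is the ideal of elements acting on $M$ with finite image.

For $SL_\infty(\mathbb Z)$ the parameters reduce to a positive integer and a finite abelian group. For $GL_\infty(\mathbb Z_p)$ we obtain a $p$-adic counterpart of the Edrei–Voiculescu theorem. We also find the ergodic conjugation-invariant measures on infinite $p$-adic matrices; the two-sided action was treated by Bufetov and Qiu [BQ]. Finally we show that the list governs all irreducible characters of $SL_n(\mathbb Z/m)$ when $n$ is large.

Our proof of an integrality statement (Lemma 3.3) parallels Phùng Hồ Hải's work on Hecke operators [Ha]. There the symmetries of tensor powers make all Schur functions nonnegative. The Poincaré series of the exterior algebra therefore falls under Edrei's theorem on Pólya frequency sequences, and a finite rank results. We attach such a series to each matrix over $R$, and its degree turns out to be the order of the image of that matrix on $M$. The main ingredient is Proposition 2.4, which reduces a character to a commuting family of projections.

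## 2. Stable linear groups and their characters

Let $R\ne0$ be an associative ring with unit. Modules are left modules. We fix a group $G$ with $E(R)\subseteq G\subseteq GL(R)$. For a two-sided ideal $I$, let $GL(R,I)$ consist of the $g\equiv1 \bmod I$, and put $G(I)=G\cap GL(R,I)$. Let $E(R,I)$ be the normal subgroup of $E(R)$ generated by the elementary matrices $e_{ij}(a)$, $a\in I$. We use the Whitehead lemma and its relative form [Ba]:

- i) $u\oplus u^{-1}\in E_{2n}(R)$ for $u\in GL_n(R)$;
- ii) $E(R,I)=[E(R),E(R,I)]=[GL(R),GL(R,I)]$.

Thus $G$ is normal in $GL(R)$, and elements of $G$ conjugate under $GL(R)$ are conjugate under $E(R)$. The conjugation-invariant homomorphisms $G(I)\to\mathbb T$ are exactly the characters of the abelian group
$$G(I)/E(R,I)\subseteq K_1(R,I)=GL(R,I)/E(R,I).$$

A character $\chi$ of $G$ defines a unitary representation $\pi$ and a faithful normal trace $\tau$ on $N=\pi(G)''$, with $\chi=\tau\circ\pi$. It is extreme if and only if $N$ is a factor [BH]. Each $u\in GL(R)$ induces a trace-preserving automorphism $\alpha_u$ of $N$, with $\alpha_u\pi(g)=\pi(u^{-1}gu)$.

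We say that $g$ is *supported* on $S\subseteq\mathbb N$ if the nonzero entries of $g-1$ lie in $S\times S$. Such elements generate a von Neumann algebra $N_S$. We call $\chi$ *multiplicative* if $\chi(gh)=\chi(g)\chi(h)$ whenever $g,h$ have disjoint supports. The following criterion goes back to Thoma.

**Lemma 2.1.** *A character is extreme if and only if it is multiplicative. In that case $\tau(xy)=\tau(x)\tau(y)$ for $x\in N_S$, $y\in N_T$ and $S\cap T=\emptyset$.*

*Proof.* Let $h_k$ be conjugates of $h$ by permutation matrices, with supports tending to infinity. A weak limit point of $\pi(h_k)$ is central, and has the same trace as $\pi(h)$ against every central element. Hence $\pi(h_k)$ converges weakly to the conditional expectation $z(h)$ of $\pi(h)$ onto the centre, and
$$\chi(gh_k)\to\tau(\pi(g)z(h))\qquad(g\in G).$$
If $N$ is a factor, then $z(h)=\chi(h)$. When $g,h$ have disjoint supports, $gh_k$ is conjugate to $gh$ for large $k$, so $\chi$ is multiplicative.

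Conversely, multiplicativity gives $\tau(\pi(g)z(h))=\chi(g)\chi(h)$ for all $g$. So every $z(h)$ is a scalar and $N$ is a factor. The last assertion follows by linearity and normality. ∎

For a module $M$ and an $m\times n$ matrix $A$ over $R$, put
$$\varphi_M(A)=|AM^n|^{-1},\qquad I_M=\{a\in R: aM\text{ is finite}\}.$$
Then $I_M$ is a two-sided ideal, and $\varphi_M(A)>0$ exactly when the entries of $A$ lie in $I_M$. Adding zero rows or columns to $A$, or multiplying it by invertible matrices, does not change $\varphi_M(A)$. For a character $\omega$ of $G(I_M)/E(R,I_M)$, define
$$\chi_{M,\omega}(g)=\begin{cases}\omega(g)\,\varphi_M(g-1),& g\in G(I_M),\\ 0,&\text{otherwise.}\end{cases}$$

**Lemma 2.2.** *The function $\chi_{M,\omega}$ is an extreme character.*

*Proof.* It is a normalized multiplicative class function. Multiplication by $\omega$ and extension by zero preserve positive definiteness. So it suffices to show that $\varphi_M(g-1)$ is positive definite on $G(I_M)$.

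Take $g_1,\dots,g_s\in G(I_M)\cap GL_n(R)$. The vectors fixed by all $g_i$ form a subgroup $L$ of finite index in $M^n$. The number $\varphi_M(g_j^{-1}g_i-1)=\varphi_M(g_i-g_j)$ is the proportion of classes $v\in M^n/L$ with $(g_i-g_j)v=0$. For each $v$ this condition is an equivalence relation on the indices, so its $0$–$1$ matrix is positive semidefinite. Now average over $v$. ∎

From here until Theorem 3.5, $\chi$ is an arbitrary extreme character. Let $V$ be the module of finitely supported rows over $R$. For $a\in V$ and $i\notin\operatorname{supp}a$, put $t_i(a)=\prod_j e_{ij}(a_j)$. If $i,j$ lie outside the supports of $a$, $b$ and $u\in GL(R)$, then
$$t_i(a+b)=t_i(a)t_i(b),\qquad [t_i(a),t_j(b)]=1,\qquad u^{-1}t_i(a)u=t_i(au).\tag{1}$$

For $J$ disjoint from $\operatorname{supp}a$, let $D_J(a)\in N$ be the projection onto the vectors fixed by all $\pi(t_j(ra))$ with $j\in J$, $r\in R$. The use of projections of this kind follows Olshanski [Ol].

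**Lemma 2.3.** *The projection $D(a)=D_J(a)$ is the same for all infinite $J$. Moreover:*

1. *the $D(a)$ commute, $D(0)=1$, and $D(a)D(b)\le D(ra+sb)$ for $r,s\in R$;*
2. *$\alpha_uD(a)=D(au)$ for $u\in GL(R)$;*
3. *$\pi(t_i(a))D(a)=D(a)$ for every $i\notin\operatorname{supp}a$;*
4. *$D(a)\in N_S$ for every infinite $S\supseteq\operatorname{supp}a$.*

*Proof.* For finite $J$, conjugation by permutations shows that $\tau(D_J(a))$ depends only on $|J|$. Passing to decreasing limits, we find the same trace for all infinite $J$. Since $D_J(a)\ge D_{\mathbb N\setminus\operatorname{supp}a}(a)$ and $\tau$ is faithful, these projections coincide. This also proves 3 and 4. For 1 and 2, choose $J$ outside all the supports involved and use (1). ∎

For a finite matrix $A$, let $D(A)$ be the product of the $D(a)$ over its rows, and put
$$\varphi(A)=\tau(D(A)).$$
The projection $D(A)$ depends only on the submodule spanned by the rows, and decreases as this submodule grows.

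**Proposition 2.4.** *Let $g\in G$ and $D=D(g-1)$. If $D=0$, then $\chi(g)=0$. Otherwise there is $\omega(g)\in\mathbb T$ such that*
$$\pi(g)D=\omega(g)D,\qquad \chi(g)=\omega(g)\,\varphi(g-1).$$

*Proof.* Let $g\in GL_n(R)$ and $A=g-1$. For a finite matrix $X$ with $n$ columns put $u_X=\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$. Then $u_Xgu_X^{-1}=g\,u_{XA}$, so $\chi(g)=\tau(\pi(g)\pi(u_{XA}))$. The $u_{XA}$ form a group, and $D$ is the projection onto its fixed vectors. The mean ergodic theorem gives
$$\chi(g)=\tau(\pi(g)D).\tag{2}$$
This settles the case $D=0$.

Now consider the following elements of $G\cap GL_{2n}(R)$:
$$g_1=g\oplus1,\qquad g_2=1\oplus g,\qquad s=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad s'=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
Put $D_i=D(g_i-1)$, $B=A\oplus A$ and $Q=D_1D_2=D(B)$. Each of these four matrices $u$ commutes with $B$. Hence $\alpha_uQ=D(Bu)=D(uB)=Q$, and the group they generate acts on the range of $Q$. We have
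$$g_1sg_1^{-1}s^{-1}=\begin{pmatrix}1&A\\0&1\end{pmatrix},\qquad g_1^{-1}s'g_1s'^{-1}=\begin{pmatrix}1&0\\A&1\end{pmatrix}.$$
By Lemma 2.3(3), the first matrix acts trivially on the range of $D_2$, and the second on the range of $D_1$. So on the range of $Q$, the element $g_1$ commutes with $s$ and $s'$. It therefore commutes there with
$$w=ss'^{-1}s=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Since $wg_1w^{-1}=g_2$, we obtain $\pi(g_1g_2^{-1})Q=Q$.

By Lemma 2.3(4), $\pi(g_i)$ and $D_i$ lie in $N_{S_i}$ for disjoint infinite sets $S_1,S_2$. Taking traces and using Lemma 2.1 gives
$$|\tau(\pi(g)D)|^2=\tau(D)^2.$$
This is equality in the Cauchy–Schwarz inequality for the vectors $\pi(g)D$ and $D$ of $L^2(N,\tau)$. Hence $\pi(g)D=\omega(g)D$ with $|\omega(g)|=1$, and (2) completes the proof. ∎

It remains to identify $\varphi$.

## 3. Schur functions and the Poincaré series of a matrix

We recall three facts about symmetric functions [Ma, Ch. I]. Write $e_k$, $p_k$ and $s_\lambda$ for the elementary, power sum and Schur functions. First,
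$$\sum_k e_kt^k=\exp\sum_{k\ge1}(-1)^{k-1}p_kt^k/k.$$
Second, for a partition $\lambda$ of $r$,
$$s_\lambda=\frac1{r!}\sum_{\sigma\in\mathfrak S_r}\zeta^\lambda(\sigma)\,p_\sigma,\tag{3}$$
where $\zeta^\lambda$ is the irreducible character and $p_\sigma$ is the product of the $p_k$ over the cycle lengths of $\sigma$. Third, every minor of $(e_{j-i})$ is a nonnegative combination of Schur functions.

A real sequence $a_0=1,a_1,\dots$ is a *Pólya frequency sequence* if all minors of $(a_{j-i})$ are nonnegative, where $a_k=0$ for $k<0$.

**Theorem 3.1** (Edrei [Ed])**.** *The generating series of a Pólya frequency sequence has the form*
$$e^{\gamma t}\prod_i\frac{1+\alpha_it}{1-\beta_it},\qquad \gamma,\alpha_i,\beta_i\ge0,\quad \sum_i(\alpha_i+\beta_i)<\infty.$$
*In particular it extends meromorphically to $\mathbb C$.*

The projections $D(a)$ generate a commutative $C^*$-algebra $C(\Omega)$, and $\tau$ defines a probability measure on $\Omega$ with full support. By Lemma 2.3(1), each $\xi\in\Omega$ gives a submodule
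$$K_\xi=\{a\in V: D(a)(\xi)=1\}.$$
Put $M_\xi=V/K_\xi$, and let $x=(x_1,x_2,\dots)^{T}$ be the column of its standard generators. Then $\varphi(A)$ is the probability that $Ax=0$. Invariant random submodules of this kind were classified for finite fields in [GO] and for $\mathbb Z$ in [BGK].

Call an event *elementary* if it is a Boolean combination of finitely many conditions $ax=0$. Lemmas 2.1 and 2.3 give the following facts.

- a) An elementary event is clopen, so it is empty if its probability is zero.
- b) Its probability does not change when $ux$ is substituted for $x$, for $u\in GL(R)$.
- c) Elementary events involving disjoint sets of generators are independent.

Fix a matrix $A$ with $n$ columns. Divide the generators into consecutive blocks $x^{(1)},x^{(2)},\dots$ of length $n$, and put $y_k=Ax^{(k)}$. Every element of $AM_\xi^n$ has the form $Abx$, where $b$ is a matrix with $n$ rows from $V$.

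**Lemma 3.2.** *Fix such a matrix $b$. As $k$ runs over the blocks that do not meet the supports of its rows, the events $y_k=Abx$ are independent, and each has probability $\varphi(A)$.*

*Proof.* For finitely many such $k$, substitute $x^{(k)}+bx$ for $x^{(k)}$. This substitution is invertible and turns the events into $y_k=0$. Apply b) and c). ∎

Suppose that $\varphi(A)>0$, and put $d=1/\varphi(A)$. Specialize the ring of symmetric functions by $p_k\mapsto d$ for all $k$, and let $m_\lambda$ be the image of $s_\lambda$. We define the *Poincaré series* of $A$ by
$$P_A(t)=\sum_{r\ge0} m_{(1^r)}t^r=(1+t)^d.$$

**Lemma 3.3.** *The coefficients of $P_A$ form a Pólya frequency sequence. The number $d$ is an integer, and at every point of $\Omega$ the sequence $(y_k)$ takes at most $d$ values.*

*Proof.* Let $Y\subseteq\mathfrak S_r$ be the stabilizer of $(y_1,\dots,y_r)$, a random Young subgroup. By Lemma 3.2, any given $l$ of the $y_k$ are all equal with probability $d^{1-l}$. By c), a permutation with $c$ cycles lies in $Y$ with probability $d^{c-r}$. Hence (3) gives
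$$m_\lambda=\frac{d^r}{r!}\;\mathbb E\sum_{\sigma\in Y}\zeta^\lambda(\sigma).\tag{4}$$
The sum is $|Y|$ times the dimension of the space of $Y$-invariants in the representation $\lambda$. Thus $m_\lambda\ge0$ for all $\lambda$. As in [Ha], all Toeplitz minors of the coefficient sequence are then nonnegative. By Theorem 3.1, $(1+t)^d$ is meromorphic, so $d$ is an integer.

For $\lambda=(1^r)$, the sum in (4) is $1$ if $y_1,\dots,y_r$ are distinct and $0$ otherwise. Since $m_{(1^{d+1})}=0$, the event that $y_1,\dots,y_{d+1}$ are distinct has probability zero. By b) the same holds for any $d+1$ indices, and by a) these events are empty. ∎

For this particular series, integrality can also be read off from the signs of the coefficients, as in the theory of particle statistics [DHR].

**Lemma 3.4.** *There is a module $M$ with $\varphi=\varphi_M$.*

*Proof.* We first show that, for each fixed $A$,
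$$|AM_\xi^n|=1/\varphi(A)\quad\text{for almost every }\xi.\tag{5}$$
If $\varphi(A)=0$, the $y_k$ are almost surely distinct by Lemma 3.2, and (5) holds. So let $\varphi(A)=1/d>0$.

Suppose that $Ab_0x,\dots,Ab_dx$ are distinct at some point of $\Omega$. By a), they are distinct with positive probability. By Lemma 3.2, each of them almost surely occurs among the $y_k$. This contradicts Lemma 3.3. Hence $|AM_\xi^n|\le d$ everywhere.

Let $\nu\le d$ be the number of values of $(y_k)$. By the Cauchy–Schwarz inequality, the proportion of pairs $k,l\le r$ with $y_k=y_l$ is at least $1/\nu$. Its expectation tends to $1/d$ as $r\to\infty$. Therefore $\mathbb E(1/\nu)\le1/d$, and $\nu=d$ almost surely. This proves (5).

For any finite set of matrices, (5) holds simultaneously at some point. So there is an ultrafilter on the set $\Omega$ that contains, for every $A$, the set where (5) holds. Let $M$ be the corresponding ultraproduct of the $M_\xi$. Then $AM^n$ is the ultraproduct of the groups $AM_\xi^n$, so $\varphi_M(A)=\varphi(A)$. ∎

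**Theorem 3.5.** *Let $R$ be any ring and let $E(R)\subseteq G\subseteq GL(R)$. The extreme characters of $G$ are exactly the functions $\chi_{M,\omega}$. Two of them, $\chi_{M,\omega}$ and $\chi_{M',\omega'}$, coincide if and only if $\varphi_M=\varphi_{M'}$ and $\omega=\omega'$.*

*Proof.* These functions are extreme characters by Lemma 2.2. Conversely, let $\chi$ be extreme, take $M$ from Lemma 3.4, and put $I=I_M$. By Proposition 2.4, $\chi$ vanishes outside $G(I)$ and equals $\omega(g)\varphi_M(g-1)$ on $G(I)$. In particular $\omega$ is invariant under conjugation.

Let $g,h\in G(I)$, and let $C$ consist of the rows of $g-1$ together with those of $h-1$. Its entries lie in $I$, so $D(C)\neq0$. Since $gh-1=g(h-1)+(g-1)$, the projection $D(C)$ lies under each of $D(g-1)$, $D(h-1)$ and $D(gh-1)$. On its range, $g$, $h$ and $gh$ act by the scalars $\omega(g)$, $\omega(h)$ and $\omega(gh)$. Hence $\omega$ is a homomorphism, and $\chi=\chi_{M,\omega}$.

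Finally, $\varphi_M(A)=|\chi_{M,\omega}(u_A)|$ for every matrix $A$. So the character determines $\varphi_M$, and then also $\omega$. ∎

## 4. The finite case

The module $M$ is finite exactly when $I_M=R$, that is, when $\chi_{M,\omega}(e_{12}(1))\neq0$.

**Theorem 4.1.** *The extreme characters of $G$ that do not vanish at $e_{12}(1)$ correspond bijectively to pairs consisting of an isomorphism class of finite modules and a character of $G/E(R)$.*

*Proof.* We must show that finite modules with $\varphi_M=\varphi_{M'}$ are isomorphic. They have the same order. They also have the same annihilator $J=\{a:\varphi_M(a)=1\}$, and $R/J$ is finite. If a finite $R/J$-module $L$ has $n$ generators and relation matrix $A$, then
$$|\operatorname{Hom}(L,M)|=|M|^n\varphi_M(A)=|\operatorname{Hom}(L,M')|.$$
We now use Lovász's counting argument [Lo]. Sorting homomorphisms by their kernels, induction on $|L|$ shows that the numbers of injective homomorphisms agree as well. Taking $L=M$ gives $M\cong M'$. ∎

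The tensor powers studied in [Ha] have the following analogue for linear groups. For symmetric groups the unitary case is treated in [LPW].

**Corollary 4.2.** *Let $H\ne0$ be a finite-dimensional Hilbert space. Let $\rho_n$ be unitary representations of $GL_n(R)$ on $H^{\otimes n}$ with $\rho_{m+n}(g\oplus h)=\rho_m(g)\otimes\rho_n(h)$. Then there are a finite module $M$, a character $\omega$ of $K_1(R)$ and an integer $k$ such that $\dim H=k|M|$ and each $\rho_n$ is a sum of $k^n$ copies of $\omega\otimes\mathbb C[M^n]$.*

*Proof.* The normalized traces define a multiplicative character, which is therefore some $\chi_{M,\omega}$. If $M$ were infinite, this character would vanish on all nontrivial permutation matrices. Then $H^{\otimes n}$ would contain the regular representation of $\mathfrak S_n$, which is impossible once $n!>(\dim H)^n$.

So $M$ is finite. With $k=\dim H/|M|$, the trace of $\rho_n$ is $k^n$ times that of $\omega\otimes\mathbb C[M^n]$. The multiplicity of $\omega|_{\mathfrak S_n}$ in $\rho_n$ is thus $k^n\binom{n+|M|-1}{n}$. It is an integer for all $n$, and the binomial coefficient grows polynomially. Hence the rational number $k$ is an integer. ∎

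## 5. The infinite case

If $R$ is an algebra over an infinite field, then $aM$ is finite only when it is zero. So every extreme character equals $\omega$ on some $G(I)$ and vanishes elsewhere. For principal ideal domains, infinite modules can be replaced by finite data.

**Theorem 5.1.** *Let $R$ be a principal ideal domain. Apart from the delta function at $1$, the extreme characters of $G$ are*
$$\chi(g)=\begin{cases}\omega(g)\,|XF^n|^{-1},& g=1+mX\in GL_n(R),\\ 0,& g\not\equiv1\bmod m.\end{cases}\tag{6}$$
*Here $mR$ is a nonzero ideal, $F$ is a finite module taken up to isomorphism, and $\omega$ is a character of $G(mR)/E(R,mR)$. Different triples give different characters.*

*Proof.* If $I_M=0$, as happens for $M=V$, we get the delta function. If $I_M=mR\ne0$, then $F=mM$ is a finite module and $mXM^n=XF^n$. This gives (6).

Conversely, given $m$ and $F$, embed $F$ in a divisible module $Q$ and take
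$$M=\{v\in Q: mv\in F\}\oplus(R/mR)^{(\mathbb N)}.$$
Then $I_M=mR$ and $mM=F$. The character determines $mR$, $\omega$ and $\varphi_F$. It therefore determines $F$, by the proof of Theorem 4.1. ∎

For fields this recovers the stable results of Kirillov and Skudlarek. For $R=\mathbb Z$ and $G=SL_\infty(\mathbb Z)$ we have $G(m\mathbb Z)=E(\mathbb Z,m\mathbb Z)$ by the congruence subgroup theorem [BMS]. Hence:

**Corollary 5.2.** *The extreme characters of $SL_\infty(\mathbb Z)$, other than the delta function, correspond bijectively to pairs $(m,F)$ of a positive integer and a finite abelian group. They are given by (6) with $\omega=1$.*

Now let $\mathcal O$ be the ring of integers of a non-archimedean local field $K$. For a commutative local ring, the determinant identifies $K_1(R,I)$ with $R^\times\cap(1+I)$ [Ba]. A positive definite function dominated by a continuous one is continuous, so extremality among continuous characters is the same as extremality among all characters. The factor $|XF^n|$ in (6) is locally constant. We obtain:

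**Corollary 5.3.** *The continuous extreme characters of $GL_\infty(\mathcal O)$ are the functions (6) with $\omega=\omega_0\circ\det$, where $\omega_0$ is a continuous character of $\mathcal O^\times\cap(1+m\mathcal O)$.*

**Corollary 5.4.** *Let $\mu$ be an ergodic probability measure on $K^{\mathbb N\times\mathbb N}$ for the conjugation action of $GL_\infty(\mathcal O)$. Then a translate of $\mu$ by a scalar matrix is invariant and ergodic under the two-sided action of $GL_\infty(\mathcal O)\times GL_\infty(\mathcal O)$. It is therefore one of the measures listed in [BQ].*

*Proof.* Fix a nontrivial continuous additive character $\psi$ of $K$. For finitely supported $X$ put $f(X)=\int\psi(\operatorname{tr}XY)\,d\mu(Y)$. Move $X$ to infinity by permutations. Every weak limit point in $L^2(\mu)$ of the functions $\psi(\operatorname{tr}XY)$ is invariant, hence equal to the constant $f(X)$. As in Lemma 2.1, it follows that $f(X\oplus X')=f(X)f(X')$.

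Let $R=\mathcal O\oplus\varepsilon K$ with $\varepsilon^2=0$. Put $\chi(1+\varepsilon X)=f(X)$, and let $\chi$ vanish elsewhere on $GL(R)$. This is a multiplicative character, so $\chi=\chi_{M,\omega}$. Here $I_M=\varepsilon L$ for a submodule $L\subseteq K$, which is open because $f$ is continuous.

On matrices over $L$, the function $\omega=f/|f|$ is a continuous character of $\operatorname{tr}X$. So it equals $\psi(c\operatorname{tr}X)$ for some $c\in K$. The translate of $\mu$ by $-c\cdot1$ has Fourier transform $\varphi_M(\varepsilon X)$, which is invariant under $X\mapsto uXv$. This translate is ergodic already for conjugation. ∎

## 6. The characters of $E_n(R)$

We return to finite rank. Let $R$ be generated as a ring by a finite set containing $1$, and let $\Sigma_n$ consist of the $e_{ij}(r)\in E_n(R)$ with $r$ in this set. We use the following bound of Ershov and Jaikin-Zapirain [EJ], due to Kassabov [Ka] for $R=\mathbb Z$. There is $c>0$ such that, for all $n\ge3$, every vector $v$ in a unitary representation of $E_n(R)$ without nonzero invariant vectors satisfies
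$$\max_{e\in\Sigma_n}\|ev-v\|\ge \frac{c}{\sqrt n}\,\|v\|.\tag{7}$$
Spectral gap is used to control limits of characters of a fixed group in [LSV]. Here the group varies, and what matters is that the constant in (7) decays more slowly than $1/n$.

**Theorem 6.1.** *Let $R$ be a finitely generated ring. Let $\chi_n$ be extreme characters of $E_n(R)$ that converge pointwise as $n\to\infty$ along some sequence. Then the limit is one of the characters $\chi_{M,\omega}$ of $E(R)$.*

*Proof.* By Lemma 2.1 and Theorem 3.5, it suffices to prove that the limit is multiplicative. Fix $g,h\in E_r(R)$ and put $k=\lfloor n/r\rfloor$. Let $g_1=g,g_2,\dots,g_k$ be the copies of $g$ in consecutive diagonal blocks of size $r$. The matrices $w$ from Proposition 2.4 show that the $g_j$ are conjugate in $E_n(R)$, and that $hg_j$ is conjugate to $h\oplus g$ for $j\ge2$.

In the factor $(N,\tau)$ of $\chi_n$, put $z=k^{-1}\sum_j\pi(g_j)$. Then $\tau(z)=\chi_n(g)$ and
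$$|\tau(\pi(h)z)-\chi_n(h\oplus g)|\le 2/k.$$
An element of $\Sigma_n$ commutes with all but at most two of the $g_j$. So conjugation by it moves $z$ by at most $4/k$ in $L^2(N,\tau)$. The only conjugation-invariant vectors are the scalars, so (7) gives $\|z-\chi_n(g)\|_2\le4\sqrt n/(ck)$. Therefore
$$|\chi_n(h\oplus g)-\chi_n(h)\chi_n(g)|\le\frac2k+\frac{4\sqrt n}{ck}\longrightarrow0.\qquad∎$$

**Corollary 6.2.** *For every finite set $T\subset SL_\infty(\mathbb Z)$ and every $\epsilon>0$ there is $n_0$ with the following property. For all $n\ge n_0$ and all $m\ge1$, every normalized irreducible character of $SL_n(\mathbb Z/m)$ is within $\epsilon$ on $T$ of the delta function or of one of the characters in Corollary 5.2. In particular, for large $n$ its value at $e_{12}(1)$ is within $\epsilon$ of the set $\{0,1,\frac12,\frac13,\dots\}$.*

*Proof.* Such a character pulls back to an extreme character of $SL_n(\mathbb Z)=E_n(\mathbb Z)$. A sequence of counterexamples with $n\to\infty$ would have a pointwise convergent subsequence, contradicting Theorem 6.1. ∎
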